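\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\Lio}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\tm}{\widetilde{m}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\var}{var}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[A dimension gap for hyperbolic networks]{A dimension gap for harmonic measure on random networks in hyperbolic space}
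\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Continued fractions with independent, identically distributed digits have dimension at most $1-c$, whatever the law of the digits. We prove a gap of this kind for the harmonic measure of random walks on any isometry invariant random network in $\HH^{n+1}$ with finite edge length $r$ per unit volume. The dimension is less than $n$, and it is at most $n-\kappa^2\exp(-C(1+r)^{1/n})$ uniformly in the transition probabilities, where $\kappa$ is the Cheeger constant of the underlying action. This gives dimension drop for Poisson--Delaunay graphs of every intensity and dimension, dimension drop for circle packings of unimodular hyperbolic triangulations, and a uniform, quantitative form of the singularity conjecture for all real hyperbolic lattices. The method also gives a gap for continued fractions whose digits come from any finite state source.
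\end{abstract}

\maketitle

\section{Introduction}

The \emph{Gauss map} $T(x)=\frac1x \bmod 1$ shifts the digits of a continued fraction $x=[a_1,a_2,\ldots]$. When the digits are independent and identically distributed, the law $\mu$ of $x$ is called a \emph{Bernoulli measure}. Kifer, Peres and Weiss \cite{kpw} discovered that these measures have a \emph{dimension gap}: their Hausdorff dimension
$$\dim\mu=\inf\{\dim A:\mu(A)=1\}$$
never exceeds $1-10^{-7}$. Jurga \cite{jurga} traced the gap to a lower bound on an asymptotic variance, which she obtained by comparing three periodic orbits.

A Bernoulli measure is the exit law, or \emph{harmonic measure}, of a random walk in the hyperbolic plane whose steps are the maps $z\mapsto 1/(a+z)$. One may therefore ask whether the gap is shared by all random walks on discrete structures in hyperbolic space. For a walk which can travel around cycles the relevant potential is not explicit, and in a random graph there are no periodic orbits to compare. We show that there is a gap nevertheless, for every invariant structure with finite edge length per unit volume.

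Let $n\geq1$, let $X=\HH^{n+1}$ with base point $o$, and let $G$ be its group of orientation preserving isometries. Let $G$ act ergodically on a standard probability space $(\Omega,\PP)$, preserving $\PP$. An \emph{invariant network} assigns measurably to each $\omega\in\Omega$ a locally finite set $V_\omega\subset X$ and a set of directed edges $E_\omega\subset V_\omega\times V_\omega$, so that $V_{g\omega}=gV_\omega$ and $E_{g\omega}=gE_\omega$. Edges are drawn as geodesic segments, and $\len$ denotes their length. The \emph{intensity} of an equivariant function $f\geq0$ on edges is
$$\langle f\rangle=\E\sum_{(x,y)\in E_\omega,\ x\in B}f_\omega(x,y),$$
where $B\subset X$ is any set of volume one. We call $r=\langle\len\rangle$ the \emph{length density} of the network.

Given equivariant weights $w_\omega:E_\omega\to[0,\infty)$, put $\pi(x)=\sum_yw(x,y)$ and discard the vertices with $\pi(x)=0$. The associated random walk $(X_k)$ moves from $x$ to $y$ with probability $w(x,y)/\pi(x)$.

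\begin{hyp}\label{hyp}
The weights satisfy $\langle w\cdot(1+\len)\rangle<\infty$ and, for almost every $\omega$ and every vertex $x$,
\begin{itemize}
\item[(a)] $\sum_yw(y,x)=\pi(x)$, and
\item[(b)] the walk from $x$ has $\liminf_k \frac1k d(x,X_k)>0$ almost surely.
\end{itemize}
\end{hyp}

Condition (a) says that $\pi$ is stationary. It holds for reversible walks and for random walks on groups. We assume no ellipticity, symmetry or connectedness. Under Hypothesis \ref{hyp} the walk from $x$ converges to a point of the $n$-sphere $\partial X$, and we write $\nu_x$ for the law of this point.

Finally, let $B_G=\{g\in G:d(o,go)\leq1\}$, with normalised Haar measure, and define the \emph{Cheeger constant} of the action by
$$\kappa=\inf_{0<\PP(U)\leq1/2}\ \frac{1}{\PP(U)}\int_{B_G}\PP(gU\triangle U)\dd g\ \in[0,2].$$
If averaging over $B_G$ has norm at most $1-\lambda$ on the mean zero functions in $L^2(\Omega)$, then $\kappa\geq\lambda$. Our main result is the following.

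\begin{thm}\label{main}
There is a constant $C$, depending only on $n$, with the following property. Consider an invariant network of length density $r<\infty$, and any weights which satisfy Hypothesis \ref{hyp}. Then almost surely, for every vertex $x$, the measure $\nu_x$ is exact dimensional, $\dim\nu_x<n$, and
$$\dim\nu_x\leq n-\kappa^2\exp\big(-C(1+r)^{1/n}\big).$$
\end{thm}

In particular $\nu_x$ is singular. The bound does not involve the weights. The assumption $r<\infty$ cannot be dropped, and the gap can be as small as $\exp(-r^b)$ for some $b>0$; see section \ref{sharp}.

\begin{cor}\label{cor}
\begin{enumerate}
\item For every $n\geq1$ and $\lambda>0$, simple random walk on the Delaunay graph of a Poisson process of intensity $\lambda$ in $\HH^{n+1}$ almost surely has harmonic measure of dimension less than $n$. For $\lambda\geq1$ the dimension is at most $n-\exp(-C\lambda^{1/(n+1)})$.
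\item Consider a unimodular random planar triangulation which is simple and one-ended, has a circle packing filling the unit disc, and whose root degree has finite second moment. Then the exit measure of simple random walk on the packing almost surely has dimension less than $1$.
\item Let $\Gamma<G$ be any lattice, choose $o$ with trivial stabiliser in $\Gamma$, and let $S\subset\Gamma$ be finite. Then $\kappa=\kappa(G/\Gamma)>0$. For every probability measure on $S$ whose support generates a non-elementary group, the hitting measure $\nu$ satisfies
$$\dim\nu\leq n-\kappa^2\exp\big(-C(1+r)^{1/n}\big),\qquad r=\frac{\sum_{s\in S}d(o,so)}{\vol(\Gamma\backslash X)}.$$
\end{enumerate}
\end{cor}

We briefly review earlier work. The \emph{singularity conjecture} of Kaimanovich and Le Prince \cite{klp} predicts that the measure $\nu$ in (3) is singular. For lattices with cusps this goes back to Guivarc'h and Le Jan \cite{glj}; see also \cite{gt}. For cocompact Fuchsian groups it was proved recently by B\'enard \cite{benard} and by Kosenko and Tiozzo \cite{kt}. Bogachev \cite{bogachev} proved it for classes of lattices in higher dimensions, which include all cocompact Kleinian groups. Part (3) covers every lattice and gives a gap which is uniform in the probability vector, as in \cite{kpw}.

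For Poisson--Delaunay graphs, singularity was conjectured by Benjamini, Paquette and Pfeffer \cite{bpp} and proved by Sakamoto \cite{sakamoto}. Dimension drop was obtained in the plane at low intensity by Carrasco, Lessa and Paquette \cite{clp}. The exit measure in (2) was constructed by Angel, Hutchcroft, Nachmias and Ray \cite{ahnr}. We know of no earlier proof of its singularity, nor of any earlier result for general invariant networks.

Our method also applies to the Gauss map. Write $\I_u$ for the interval of points whose expansion begins with the word $u$. A $T$-invariant measure $\mu$ has \emph{rank at most $q$} if the matrix $(\mu(\I_{uv}))_{u,v}$, indexed by finite words, has rank at most $q$. Bernoulli measures have rank one. If a stationary Markov chain on $q$ hidden states emits a random digit at each transition, the resulting measure has rank at most $q$, although its digits typically have unbounded memory.

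\begin{thm}\label{gauss}
There is an absolute constant $C$ such that $\dim\mu\leq1-e^{-Cq}$ for every ergodic $T$-invariant probability measure $\mu$ of rank at most $q$.
\end{thm}

The proof of Theorem \ref{main} has three steps. The endpoints of two-sided trajectories define a random measure $m$ on the space of geodesics. A trajectory joining the two sides of a hyperplane must use an edge which crosses it, so across the hyperplane $m$ is a sum of $O(r)$ product measures per unit area. Next, if the dimension is close to $n$, an entropy argument shows that $m$ is close to the Liouville measure. Finally, the Liouville measure has infinite rank per unit area, and we estimate its distance from the measures of rank $O(r)$. This estimate plays the role of the variance bound in \cite{jurga}.

Several of these ideas have precedents. Currents associated to Markov chains were studied by Kaimanovich \cite{kai94}. Comparing this current with the Liouville current by Fourier analysis is the method of \cite{kt}, and surface subgroups of Kleinian groups are used in \cite{bogachev}. Our last step is a relative of those arguments, in which a hyperplane in general position takes the place of a subgroup. That maximal entropy forces invariance is a principle of Ledrappier and Young \cite{ly}. Effective versions by Pinsker's inequality appear in \cite{kadyrov}, and stationary dyadic magnification in \cite{hochman}.

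Section 2 contains preliminaries, and sections 3, 4 and 5 carry out the three steps. We prove Theorem \ref{main} and Corollary \ref{cor} in section 6 and Theorem \ref{gauss} in section 7. Section 8 concerns the limits of the result.

\section{Preliminaries}

In sections 2--6 the positive constants $c,C$ depend only on $n$ and on any compact set which has been fixed.

\subsection{Local dimension.}\label{locdim}
The local dimension of a Radon measure $\sigma$ at $x$ is the limit of $\log\sigma(B(x,t))/\log t$ as $t\to0$. If it exists and is constant almost everywhere, $\sigma$ is \emph{exact dimensional} and the constant is $\dim\sigma$. We use two standard facts about the corresponding upper and lower limits. If $\sigma\ll\nu$, they are the same for $\sigma$ and $\nu$ at $\sigma$-almost every point. Also, at $\sigma$-almost every point they can be computed with the cubes of any fixed dyadic grid in place of balls.

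\subsection{Currents.}
We use the upper half-space model, so $\partial X=\R^n\cup\{\infty\}$. The space of oriented geodesics is $Y=\{(\xi,\eta)\in(\partial X)^2:\xi\neq\eta\}$. The map $g\mapsto(g\infty,g0)$ identifies $Y$ with $G/Z$, where $Z$ is generated by the rotations and dilations of $\R^n$. Up to a scalar, the only $G$-invariant Radon measure on $Y$ is the \emph{Liouville measure}
$$\textup{d}\Lio=|\xi-\eta|^{-2n}\dd\xi\dd\eta.$$

A \emph{random current} is a measurable family of Radon measures $m_\omega$ on $Y$ with $m_{g\omega}=gm_\omega$ and $\E m=\Lio$. It lifts to a family of right $Z$-invariant measures on $G$,
$$\tm_\omega(\varphi)=\int_{G/Z}\int_Z\varphi(gz)\dd z\dd m_\omega(gZ).$$
We normalise Haar measure on the unimodular group $G$ so that it equals $\E\tm$.

\subsection{Palm measure.}
Fix a random current, and give $\Omega\times G$ the measure $\textup{d}\PP(\omega)\dd\tm_\omega(g)$. Call a function $f$ \emph{intrinsic} if, for each $h\in G$, we have $f(h\omega,hg)=f(\omega,g)$ almost everywhere. If $f\geq0$ is intrinsic then $\varphi\mapsto\E\,\tm(f\varphi)$ is left invariant, so
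\begin{equation}\label{palm}
\E\,\tm(f\varphi)=\hE[f]\int_G\varphi
\end{equation}
for a number $\hE[f]$. This defines the \emph{Palm measure}, a probability measure on intrinsic events. It is preserved by $g\mapsto gz$ for $z\in Z$. By a monotone class argument, (\ref{palm}) extends to test functions which depend on an intrinsic random element $\zeta$:
\begin{equation}\label{palm2}
\E\int f\,\varphi(\zeta,g)\dd\tm(g)=\hE\Big[f\int_G\varphi(\zeta,h)\dd h\Big].
\end{equation}

\subsection{Convolution on a hyperplane.}\label{wall}
Let $W\subset X$ be the vertical hyperplane $\{x_n=0\}$. It bounds two open half-spaces $X^\pm$, with open ideal boundaries $D^\pm=\{x\in\R^n:\pm x_n>0\}$. Orthogonal projection identifies both $D^-$ and $D^+$ with $W=\HH^n$. These identifications commute with the orientation preserving isometries of $W$, which we regard as elements of $G$. In coordinates $p=(u,y)$, $q=(u',y')\in\R^{n-1}\times(0,\infty)$, the restriction of $\Lio$ to $D^-\times D^+$ has density
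$$K(p,q)=\Big(\frac{yy'}{|u-u'|^2+(y+y')^2}\Big)^n=\Big(2\cosh\frac{d(p,q)}2\Big)^{-2n}$$
with respect to hyperbolic volume. Since spheres of radius $t$ in $\HH^n$ have area $O(e^{(n-1)t})$,
\begin{equation}\label{tail}
\int_{d(p,q)>R}K(p,q)\dd q\leq Ce^{-R}\qquad(R\geq0).
\end{equation}

We identify kernels with operators on $L^2(\HH^n)$. By the spherical Plancherel theorem \cite{helgason}, a radial kernel acts as a spectral multiplier, whose value at $\lambda\geq0$ is its eigenvalue on the function $y^{(n-1)/2+i\lambda}$. Integrating first in $u'$, and then using Stirling's formula, we find that the multiplier of $K$ is
\begin{equation}\label{mult}
c\int_0^\infty\frac{y^{(n-1)/2+i\lambda}}{(1+y)^{n+1}}\dd y=\frac{c}{n!}\,\Big|\Gamma\Big(\frac{n+1}2+i\lambda\Big)\Big|^2\geq c'e^{-\pi\lambda}.
\end{equation}
Let $\Pi_L$ be the projection whose multiplier is $\mathbf 1_{[0,L]}$. The Plancherel density is comparable to $\lambda^{n-1}$ for $\lambda\geq\frac12$, so
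\begin{equation}\label{weyl}
\Pi_L(p,p)\geq cL^n\qquad(L\geq1).
\end{equation}

\subsection{Von Neumann dimension.}
Fix a torsion free cocompact lattice $\Lambda$ of orientation preserving isometries of $W$, and a fundamental domain $F$ with non-empty interior. This lattice is only a device for measuring dimension per unit area, and need not preserve any realisation of the network. The bounded random operators on $L^2(\HH^n)$ which satisfy $A_{\gamma\omega}=\gamma A_\omega\gamma^{-1}$ for $\gamma\in\Lambda$ form a von Neumann algebra, with trace
$$\tau(A)=\frac{\E\operatorname{Tr}(\mathbf 1_FA\mathbf 1_F)}{\vol F}.$$
We write $\norm{A}_2^2=\tau(A^*A)$, and $\norm{A}$ for the operator norm.

\begin{lma}\label{vn}
Let $(a_e)$ be a random countable family of vectors in $L^2(\HH^n)$, each attached to a point of $W$, and suppose that the family is $\Lambda$-equivariant. Let $N$ be the number of vectors attached to points of $F$, and let $J$ be the projection onto the closed span of the whole family. Then $\tau(J)\leq\E N/\vol F$.
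\end{lma}

\begin{proof}
The space $L^2(\Omega;L^2(\HH^n))$ is a Hilbert module over $L^\infty(\Omega)\rtimes\Lambda$, and $\tau(J)\vol F$ is the von Neumann dimension of the range of $J$; see \cite{gaboriau,luck}. Enumerate the vectors attached to $F$ measurably and normalise the non-zero ones. This gives generators $v_1,v_2,\ldots$ of the range, with $v_j$ supported on the event $\{N\geq j\}$. The cyclic module generated by a vector supported on an event has dimension at most the probability of that event. Since dimension is countably subadditive, the range has dimension at most $\sum_j\PP(N\geq j)=\E N$.
\end{proof}

\section{The current of the walk}

In sections 3--5 we fix an invariant network with $r<\infty$, and non-zero weights which satisfy Hypothesis \ref{hyp}. Let $\mathbf P_x$ be the law of the two-sided path $(X_k)_{k\in\Z}$ with $X_0=x$ whose future is our walk, and whose past is an independent walk stepping from $x'$ to $y$ with probability $w(y,x')/\pi(x')$. By Hypothesis \ref{hyp}(a), the $\sigma$-finite measure $\mathbf Q_\omega=\sum_x\pi(x)\mathbf P_x$ is shift invariant.

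\begin{lma}\label{ends}
Almost surely, $\mathbf Q_\omega$-almost every path has distinct limits $\xi=\lim X_{-k}$ and $\eta=\lim X_k$ in $\partial X$. Moreover, for some $v>0$ the point $X_k$ is within $o(k)$ of the point at distance $vk$ along the ray from $X_0$ to $\eta$.
\end{lma}

\begin{proof}
Restrict $\textup{d}\PP\dd\mathbf Q_\omega$ to the paths with $X_0$ in a fixed ball. This measure is finite, and by the mass transport principle \cite{bs} the shift preserves it on $G$-invariant events. The step length is integrable, so $d(X_k,X_{k+1})=o(|k|)$. By Kingman's theorem and Hypothesis \ref{hyp}(b), both $d(X_0,X_k)/k$ and $d(X_0,X_{-k})/k$ tend to the same shift invariant limit $v>0$. These properties imply that each half of the path stays within $o(k)$ of a ray traversed at speed $v$ \cite[Theorem 7.2]{kai00}. If $\xi=\eta$ then $d(X_{-k},X_k)=o(k)$. But by stationarity $d(X_{-k},X_k)/2k\to v$ in probability.
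\end{proof}

Let $\check\nu_x$ be the law of $\xi$ under $\mathbf P_x$. Let $E^W_\omega$ be the set of edges which lead from $X^-$ to $X^+$, and attach each of them to the point at which it meets $W$. The Haar measure of the set of isometries which move a given segment so that it crosses $F$ is proportional to the length of the segment. This gives the Crofton formula
\begin{equation}\label{crofton}
\E\sum_{e\in E^W\text{ attached to }F}f(e)=c\,\langle f\cdot\len\rangle\vol F.
\end{equation}

\begin{prop}\label{current}
After multiplying the weights by a constant, there is a random current $m$ with the following properties.
\begin{enumerate}
\item $m_\omega$ has the same null sets as $\sum_x\check\nu_x\otimes\nu_x$.
\item There are finite measures $\alpha_e$ on $D^-$ and $\beta_e$ on $D^+$, depending $\Lambda$-equivariantly on $\omega$ and $e\in E_\omega^W$, such that
$$m_\omega|_{D^-\times D^+}=\sum_{e\in E^W_\omega}\alpha_e\otimes\beta_e.$$
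\end{enumerate}
\end{prop}

\begin{proof}
Call an integer valued function $t$ of the path a \emph{clock} if shifting the path decreases $t$ by one. The first time at which $d(o,X_k)$ is minimal is an example. For $U\subset Y$ put
$$m_\omega(U)=\mathbf Q_\omega\big((\xi,\eta)\in U,\ t=0\big).$$
The event $\{(\xi,\eta)\in U\}$ is shift invariant, and $\{t=0\}$ is a fundamental domain for the shift on it. Hence any clock defined on this event gives the same value. It follows that $m_{g\omega}=gm_\omega$. Also $m_\omega(U)=0$ if and only if $\mathbf Q_\omega((\xi,\eta)\in U)=0$, which is (1).

Almost surely no vertex lies on $W$. For $(\xi,\eta)\in D^-\times D^+$ use the last visit to $X^-$ as the clock. The Markov property gives (2), where for $e=(x,y)$
$$\alpha_e=w(e)\,\check\nu_x|_{D^-},\qquad\beta_e(A)=\mathbf P_y\big(\eta\in A\cap D^+,\ X_k\in X^+\text{ for all }k\geq0\big).$$
By (2), $\Lambda$-invariance and (\ref{crofton}),
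$$\E\,m(F\times D^+)=\E\sum_{e\text{ attached to }F}\alpha_e(D^-)\beta_e(D^+)\leq c\,\langle w\cdot\len\rangle\vol F<\infty.$$
Thus $\E m$ is a non-zero $G$-invariant measure which is finite on a non-empty open set. It is therefore a multiple of $\Lio$, and $m_\omega$ is almost surely Radon. We rescale the weights so that the multiple is one.
\end{proof}

\section{Currents of nearly full dimension}

In this section we show that $m$ is close to $\Lio$ if the harmonic measures have dimension close to $n$. We first express the dimension as an average entropy.

Choose measurably finite measures $\nu$ and $\check\nu$ which are combinations, with positive coefficients, of all the $\nu_x$ and of all the $\check\nu_x$ respectively. By Proposition \ref{current}(1) we have $m\ll\check\nu\otimes\nu$. So we can write $m=\int\delta_\xi\otimes\sigma_\xi\dd\check\nu(\xi)$, where $\sigma_\xi\ll\nu$ is a Radon measure on $\partial X\setminus\{\xi\}$. For $g\in G$ let $\sigma_g$ be the image of $\sigma_{g\infty}$ under $g^{-1}$, a Radon measure on $\R^n$. By uniqueness of disintegration it is intrinsic up to a scalar.

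Let $u_x\in G$ be the translation by $x\in\R^n$. The element $gu_x$ corresponds to the geodesic $(g\infty,gx)$. Hence the conditional measure of $\tm$ on the coset $\{gu_x:x\in\R^n\}$ is proportional to $\textup{d}\sigma_g(x)$.

A \emph{grid} is a nested sequence $\D=(\D_k)_{k\in\Z}$, in which $\D_k$ is a translate of the standard partition of $\R^n$ into cubes of side $2^{-k}$. Grids form a compact group, whose Haar measure is invariant under translations and under dilation by $2$. We adjoin an independent random grid to the pair $(\omega,g)$. Let $Q_k\in\D_k$ be the cube containing $0$. Let $\mathbf p_k$ be the probability vector formed by the $2^n$ ratios $\sigma_g(Q)/\sigma_g(Q_k)$, where $Q$ runs over the children of $Q_k$. Write $H(\mathbf p_k)$ for its entropy, and $\mathbf u$ for the uniform probability vector.

\begin{lma}\label{dimension}
Almost surely, for every vertex $x$, the measures $\nu_x$ and $\check\nu_x$ are exact dimensional and have the same dimension. If these dimensions are almost surely all at least $n-\epsilon$, then
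$$\hE\norm{\mathbf p_k-\mathbf u}_1\leq\sqrt{2\epsilon}\qquad(k\in\Z).$$
\end{lma}

\begin{proof}
For a function $f$ of $(\omega,g,\D)$ let
$$\bar f(\omega,g,\D)=\frac1{\sigma_g(Q_0)}\int_{Q_0}f(\omega,gu_x,\D-x)\dd\sigma_g(x).$$
This is a conditional expectation, so $\bar f\varphi$ and $f\bar\varphi$ have the same integral. Take $f\geq0$ intrinsic, and let $\varphi\geq0$ be a function on $G$. Then $\bar\varphi$ is an average of right translates of $\varphi$ against an intrinsic probability measure. So (\ref{palm2}) and unimodularity give $\hE\bar f=\hE f$.

Put $I_k=\log(\sigma_g(Q_k)/\sigma_g(Q_{k+1}))$. Then $\bar I_0=H(\mathbf p_0)$, and hence $\hE I_0=\hE H(\mathbf p_0)$. Let $z\in Z$ be the map $x\mapsto x/2$. The transformation $(g,\D)\mapsto(gz,2\D)$ preserves the Palm measure and shifts the sequences $(I_k)$ and $(\mathbf p_k)$. By the ergodic theorem, $-\frac1k\log_2\sigma_g(Q_k)$ converges almost surely to a limit $\delta^+$, and
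\begin{equation}\label{entropy}
\hE H(\mathbf p_0)=\hE[\delta^+]\log2.
\end{equation}
By section \ref{locdim}, for $m$-almost every $(\xi,\eta)$ this limit is the local dimension of $\sigma_\xi$ at $\eta$, and therefore that of $\nu$ at $\eta$. We denote it by $\delta^+(\eta)$. Exchanging the endpoints shows that $\check\nu$ has a local dimension $\delta^-(\xi)$ almost everywhere.

To compare the two, consider for $j,k\geq1$ the intrinsic function
$$M(j,k)=m\big(g\{|x|\geq2^j\}\times g\{|x|\leq2^{-k}\}\big),$$
where the first set includes $\infty$. The set $g\{|x|\geq2\}$ lies between two neighbourhoods $U_1\subset U_2$ of $\xi$ whose closures miss $\eta$, and these can be taken from a fixed countable family. Each measure $m(U_i\times\cdot)$ is absolutely continuous with respect to $\nu$, and $\eta$ is a typical point for it. Hence $-\frac1k\log_2M(1,k)\to\delta^+$ almost surely. In the same way $-\frac1k\log_2M(k,1)\to\delta^-$.

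Replacing $g$ by $gz^{k-1}$ turns $M(k,1)$ into $M(1,k)$, and it preserves both the Palm measure and $\delta^\pm$. Comparing limits in probability gives $\delta^-(\xi)=\delta^+(\eta)$ for $m$-almost every $(\xi,\eta)$. By Proposition \ref{current}(1) this holds almost everywhere for each product $\check\nu_x\otimes\nu_x$, so both sides are almost everywhere equal to a constant depending on $x$. This proves the first assertion.

If all the constants are at least $n-\epsilon$, then $\hE[n\log2-H(\mathbf p_0)]\leq\epsilon$ by (\ref{entropy}). Pinsker's inequality states that $\norm{\mathbf p_0-\mathbf u}_1^2\leq2(n\log2-H(\mathbf p_0))$. Jensen's inequality and stationarity complete the proof.
\end{proof}

\begin{prop}\label{close}
Suppose that almost surely $\dim\nu_x\geq n-\epsilon$ for all $x$, and that either $\epsilon=0$ or $\kappa>0$. Put $\epsilon_1=0$ in the first case and $\epsilon_1=\sqrt\epsilon/\kappa$ in the second. Then for every smooth $\Phi$ supported in a fixed compact subset of $Y$,
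\begin{equation}\label{closeeq}
\E\,|m(\Phi)-\Lio(\Phi)|\leq C\epsilon_1\norm{\Phi}_{C^2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi$ be a smooth function supported in a fixed compact set $\K\subset G$.

First suppose that $\int\varphi(gu_x)\dd x=0$ for every $g$. For $g\in\K$ the function $f(x)=\varphi(gu_x)$ has integral zero and is supported in a fixed ball about $0$. Fix $k_0$ so that this ball lies in $Q_{k_0}$ with probability at least $\frac12$, and consider a grid for which it does. Let $f_k$ be obtained by replacing $f$ with its Lebesgue average on each cube of $\D_k$. Then $f_{k_0}=0$ and $f_k\to f$ uniformly. For $Q\in\D_k$,
$$\int_Q(f_{k+1}-f_k)\dd\sigma_g=\sum_{Q'\text{ a child of }Q}\big(\sigma_g(Q')-2^{-n}\sigma_g(Q)\big)\big(f_{k+1}|_{Q'}-f_k|_Q\big).$$
The last factor is $O(2^{-k}\norm\varphi_{C^1})$, and it vanishes unless $Q\subset Q_{k_0}$. Summing over $Q$ and $k$ and averaging over the grid, we obtain
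$$|\sigma_g(f)|\leq C\norm\varphi_{C^1}\int_{|x|\leq C}\Delta(\omega,gu_x)\dd\sigma_g(x),\qquad\Delta=\sum_{k\geq k_0}2^{-k}\int\norm{\mathbf p_k-\mathbf u}_1\dd\D.$$
Integrating over the cosets which meet $\K$ gives $|\tm(\varphi)|\leq C\norm\varphi_{C^1}\,\tm(\Delta\mathbf 1_{\K'})$, where $\K'$ is a larger compact set. By (\ref{palm}) and Lemma \ref{dimension},
\begin{equation}\label{horo}
\E|\tm(\varphi)|\leq C\sqrt\epsilon\,\norm\varphi_{C^1}.
\end{equation}
Since $\dim\check\nu_x=\dim\nu_x$, we may exchange the endpoints. So (\ref{horo}) also holds if $\varphi$ has integral zero on every coset of the opposite horospherical subgroup.

Next suppose only that $\int_G\varphi=0$. The Lie algebra of $G$ is the direct sum of the Lie algebras of $Z$ and of the two horospherical subgroups. Choose a basis of left invariant vector fields $\partial_i$ adapted to this sum. Since $G$ is connected, $\varphi$ is the divergence of a compactly supported vector field. The usual construction, by a partition of unity and integration in coordinates, gives $\varphi=\sum_i\partial_i\varphi_i$, with supports in a fixed compact set and $\norm{\varphi_i}_{C^2}\leq C\norm\varphi_{C^2}$. If $\partial_i$ is tangent to $Z$ then $\tm(\partial_i\varphi_i)=0$, and otherwise (\ref{horo}) applies to $\partial_i\varphi_i$. Thus
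\begin{equation}\label{meanzero}
\E|\tm(\varphi)|\leq C\sqrt\epsilon\,\norm\varphi_{C^2}.
\end{equation}

Now fix a smooth, compactly supported $\psi\geq0$ with $\int_G\psi=1$, and put $\rho(\omega)=\tm_\omega(\psi)$. Then $\E\rho=1$. Applying (\ref{meanzero}) to $\psi(h\,\cdot)-\psi$ gives $\norm{\rho\circ h-\rho}_{L^1}\leq C\sqrt\epsilon$ for $h\in B_G$. If $\epsilon=0$ then $\rho=1$ by ergodicity. Otherwise let $\rho_0$ be a median of $\rho$, and apply the definition of $\kappa$ to the level sets of $\rho$:
$$\kappa\norm{\rho-\rho_0}_{L^1}=\kappa\int_0^\infty\min\{\PP(\rho>t),\PP(\rho\leq t)\}\dd t\leq\int_{B_G}\norm{\rho\circ h-\rho}_{L^1}\dd h.$$
In either case $\norm{\rho-1}_{L^1}\leq C\epsilon_1$. For general $\varphi$ we apply (\ref{meanzero}) to $\varphi-\psi\int\varphi$, and deduce that $\E|\tm(\varphi)-\int\varphi|\leq C\epsilon_1\norm\varphi_{C^2}$.

Finally take $\varphi(g)=\Phi(g\infty,g0)\chi(g)$, where $\chi$ is a fixed smooth compactly supported function with $\int_Z\chi(gz)\dd z=1$ over the given compact subset of $Y$.
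\end{proof}

\section{Currents of finite rank}

We now show that the decomposition in Proposition \ref{current}(2) keeps $m$ away from $\Lio$.

\begin{prop}\label{far}
Suppose that (\ref{closeeq}) holds for some $\epsilon_1\geq0$. Then
$$\epsilon_1\geq\exp\big(-C(1+r)^{1/n}\big).$$
\end{prop}

\begin{proof}
Let $L\geq1$ be a parameter. Choose a smooth radial kernel $S\geq0$ on $\HH^n$ with integral one, supported within distance $c/L\leq1$ of the diagonal, and with $C^2$ norm at most $CL^{n+2}$. The spherical function with parameter $\lambda$ equals $1+O((1+\lambda^2)t^2)$ at distance $t$. So, if $c$ is small, the multiplier of $S$ is at least $\frac12$ on $[0,L]$.

Using the identifications of section \ref{wall}, define the kernels
$$A_\omega(p,q)=\int_{D^-\times D^+}S(p,\xi)S(q,\eta)\dd m_\omega(\xi,\eta),\qquad A_0=\E A=SKS.$$
We estimate the quantity
$$\theta=\E\int|A_\omega(p,q)-A_0(p,q)|\dd q$$
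from above and from below. The expected value of the integrand is invariant under the orientation preserving isometries of $W$. So $\theta$ does not depend on $p$, and it is unchanged if we integrate in $p$ instead of $q$.

\emph{Upper bound.} Fix $p$. The functions $S(p,\cdot)\otimes S(q,\cdot)$ are supported in a compact subset of $Y$ which does not depend on $q$ or $L$. When $d(p,q)\leq R$, their $C^2$ norms on $Y$ are at most $CL^Ce^{CR}$. We use (\ref{closeeq}) for these $q$, and (\ref{tail}) together with $\E|A-A_0|\leq2A_0$ for the others. This gives
\begin{equation}\label{upper}
\theta\leq C\epsilon_1L^Ce^{CR}+Ce^{-R}\qquad(R\geq0).
\end{equation}

\emph{Lower bound.} Write $\Pi=\Pi_L$. By (\ref{mult}) the multiplier of $A_0$ is at least $a=ce^{-\pi L}$ on $[0,L]$, where we take $a\leq1$. Hence there is a multiplier $B$ with
$$A_0B=\Pi,\qquad\norm B_2\leq a^{-1}\norm\Pi_2.$$
Also $\norm{A_0}\leq C$, by (\ref{tail}).

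The kernel $A_\omega$ need not define a bounded operator, so we truncate it. Let
$$U=\Big\{p:\int|A-A_0|(p,q)\dd q\leq\frac a2\Big\},\qquad U'=\Big\{q:\int|A-A_0|(p,q)\dd p\leq\frac a2\Big\},$$
and put $A'=\mathbf 1_UA\mathbf 1_{U'}$. By Schur's test $\norm{A'-\mathbf 1_UA_0\mathbf 1_{U'}}\leq a/2$. By Markov's inequality a given point lies outside $U$ with probability at most $2\theta/a$, and likewise for $U'$. Since $\Pi$ and $B$ are deterministic radial kernels, it follows that
$$\norm{\mathbf 1_{U^c}\Pi}_2\leq\sqrt{2\theta/a}\,\norm\Pi_2,\qquad\norm{\mathbf 1_{U'^c}B}_2\leq\sqrt{2\theta/a}\,\norm B_2.$$

By Proposition \ref{current}(2),
$$A'(p,q)=\sum_{e\in E^W}a_e(p)b_e(q),\qquad a_e=\mathbf 1_U\,S\alpha_e,\quad b_e=\mathbf 1_{U'}S\beta_e.$$
The functions $a_e$ and $b_e$ are non-negative, bounded and integrable. For $0\leq f\in L^2$ the series $A'f=\sum_e(\int b_ef)\,a_e$ converges monotonically, and hence in $L^2$. So $(1-J)A'=0$, where $J$ is the projection onto the closed span of the $a_e$.

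By Lemma \ref{vn} and (\ref{crofton}) we have $\tau(J)\leq Cr$. In view of (\ref{weyl}), we can now fix $L=C(1+r)^{1/n}$ so that $\tau(\Pi)\geq2\tau(J)$. Then
$$\norm{(1-J)\Pi}_2^2\geq\tau(\Pi)-\tau(J)\geq\tfrac12\norm\Pi_2^2.$$
On the other hand,
$$\Pi=\mathbf 1_{U^c}\Pi+\mathbf 1_UA_0\mathbf 1_{U'^c}B+(\mathbf 1_UA_0\mathbf 1_{U'}-A')B+A'B,$$
and $1-J$ annihilates the last term. Dividing by $\norm\Pi_2$, we obtain
$$\frac1{\sqrt2}\leq\sqrt{\frac{2\theta}a}\Big(1+\frac Ca\Big)+\frac12.$$
Therefore $\theta\geq ca^3\geq c'e^{-3\pi L}$.

Finally take $R=3\pi L+C$ in (\ref{upper}), with $C$ so large that the last term there is at most $\theta/2$. This gives $\epsilon_1\geq e^{-CL}$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
Exact dimensionality is part of Lemma \ref{dimension}. Let $\epsilon\geq0$, and suppose that the set $V'=\{x:\dim\nu_x\geq n-\epsilon\}$ is non-empty with positive probability. If $w(x,y)>0$ then $\nu_y\ll\nu_x$, so $\dim\nu_y=\dim\nu_x$. Hence no edge of positive weight enters or leaves $V'$. The restriction of the weights to $V'$ therefore satisfies Hypothesis \ref{hyp}, and it defines the same walk on $V'$.

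Apply Propositions \ref{close} and \ref{far} to the restricted weights. They show that $\epsilon\neq0$, and that $\sqrt\epsilon\geq\kappa\exp(-C(1+r)^{1/n})$. These are the two bounds claimed.
\end{proof}

By ergodic decomposition, the conclusion $\dim\nu_x<n$ also holds for actions which are not ergodic.

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Give both orientations of each Delaunay edge weight one. The speed is positive by \cite{bpp,paquette}. If two points $x,y$ at distance $t$ are adjacent, then some ball of radius $t/2$ with $x$ on its boundary contains no Poisson point. This ball contains one of $Ce^{Ct}$ balls of radius $t/4$ which depend only on $x$ and $t$. By Mecke's formula, for $j=0,1$,
$$\langle\len^j\rangle\leq C\lambda^2\int_0^\infty t^{n+j}\exp(Ct-c\lambda t^{n+1})\dd t<\infty.$$
So Hypothesis \ref{hyp} holds, $r<\infty$, and $r\leq C\lambda^{n/(n+1)}$ when $\lambda\geq1$. By the Fock space decomposition, the mean zero functions of the Poisson process embed in a multiple of the regular representation of $G$. As $G$ is not amenable, $\kappa$ is bounded below independently of $\lambda$. Now apply Theorem \ref{main}.

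(2) Here $n=1$. Regard the disc as $\HH^2$ and place each vertex at the hyperbolic centre of its circle. The packing is unique up to isometry, the faces become geodesic triangles tiling $\HH^2$, and the walk has positive hyperbolic speed; see \cite{ahnr}. Let $\rho$ be the root.

We pass to an invariant network by the usual Palm inversion. Move the rooted packing by an isometry distributed according to Haar measure, and retain the configurations in which $o$ lies in a triangle incident to $\rho$. Each triangle has area at most $\pi$, so the total mass is at most $\pi\,\E\deg\rho<\infty$. Normalise and forget the root. By the mass transport principle the resulting law is isometry invariant, and the packing seen from a typical vertex has the original law.

A disc of the packing, with centre $x$ and radius $R_x$, is covered by the $\deg x$ triangles incident to $x$. Thus $2\pi(\cosh R_x-1)\leq\pi\deg x$, and so $R_x\leq\log(2+\deg x)$. By mass transport again, $\langle1+\len\rangle$ is a constant multiple of
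$$\E\sum_{y\sim\rho}(1+R_\rho+R_y)=\E\big[(1+2R_\rho)\deg\rho\big]<\infty.$$
So Theorem \ref{main} applies, with unit weights, to almost every ergodic component.

(3) Take $\Omega=G/\Gamma$, which has a spectral gap \cite{bekka}. Let $V_{g\Gamma}=g\Gamma o$, and give the edge $(g\gamma o,g\gamma so)$ the probability of $s$ as its weight. The length density is the stated $r$, and Hypothesis \ref{hyp}(a) is immediate. The speed is positive by \cite[Theorem 7.3]{kai00}. Each $\nu_x$ is a M\"obius image of $\nu$, so the bound follows from Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{gauss}}

Here the division of the digits into past and future takes the place of the hyperplane $W$. Let $\chi=\int\log|T'|\dd\mu$. By \cite[Theorem 4.1]{kpw} there is an absolute constant $\chi_0$ such that $\dim\mu\leq\frac9{10}$ whenever $\chi_0<\chi\leq\infty$. So we may assume that $\chi\leq\chi_0$. Then the entropy $h$ is finite and $\dim\mu=h/\chi$. It suffices to show that $\epsilon=\chi-h$ is at least $e^{-Cq}$.

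Let $\mu_T$ be the Gauss measure. Its normalised transfer operator is
$$\mathcal Mf(x)=\sum_{a\geq1}g_a(x)f\Big(\frac1{a+x}\Big),\qquad g_a(x)=\frac{1+x}{(a+x)(a+1+x)},$$
and it satisfies $\var\mathcal Mf\leq\frac12\var f$, where $\var$ denotes total variation \cite[\S2.1]{ik}. Let $p_a(x)$ be the conditional probability under $\mu$ that the first digit of a point is $a$, given that its image under $T$ is $x$. The functions $-\log g_{a_1}\circ T$ and $\log|T'|$ differ by a bounded coboundary, so
$$\epsilon=\int\sum_ap_a\log\frac{p_a}{g_a}\dd\mu.$$
By invariance and Pinsker's inequality, $|\mu(f)-\mu(\mathcal Mf)|\leq\sqrt{2\epsilon}\,\var f$. Apply this to $f=\mathcal M^k\mathbf 1_J$, where $J$ is an interval, and sum over $k\geq0$. We obtain
\begin{equation}\label{interval}
|\mu(J)-\mu_T(J)|\leq6\sqrt\epsilon.
\end{equation}

For $0\leq i\leq q$ put $x_i=(q+1+i)/(2q+2)$. Let $v_i$ be the word formed by the digits of the rational number $x_i$ followed by a large digit $N$, and let $u_i$ be its reversal. The interval $\I_{v_i}$ lies within $1/N$ of $x_i$ and has length at least $c(qN)^{-2}$.

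Consider the intervals $J_{ij}=\I_{u_i}\cap T^{-|u_i|}[0,x_j]$. The $q+1$ measures $A\mapsto\mu(\I_{u_i}\cap T^{-|u_i|}A)$ are linearly dependent on cylinders, and hence on all Borel sets. So the matrix $(\mu(J_{ij}))$ is singular. On the other hand, the natural extension of $\mu_T$ has density $(1+xy)^{-2}/\log2$, whence
$$\frac{\log2}{|\I_{v_i}|}\,\mu_T(J_{ij})=\frac1{|\I_{v_i}|}\int_{\I_{v_i}}\frac{x_j}{1+x_jy}\dd y=\frac1{x_i+x_j^{-1}}+O\Big(\frac1N\Big).$$
By (\ref{interval}), the Cauchy matrix $\big(1/(x_i+x_j^{-1})\big)$ therefore differs from a singular matrix by $O(N^{-1}+q^2N^2\sqrt\epsilon)$ in each entry.

We have $\prod_{k\neq i}|x_i-x_k|\geq q!\,(4q+4)^{-q}\geq e^{-Cq}$, and the same bound holds for the reciprocals $x_i^{-1}$. Cauchy's formula then shows that the inverse of the Cauchy matrix has entries of size at most $e^{Cq}$. Hence
$$N^{-1}+q^2N^2\sqrt\epsilon\geq e^{-C'q}$$
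for an absolute constant $C'$. Taking $N=\lceil2e^{C'q}\rceil$ completes the proof. \qed

\section{Sharpness and generalisations}\label{sharp}

The discretisation of Brownian motion due to Furstenberg and to Lyons and Sullivan \cite{ls} gives random walks on cocompact lattices which satisfy Hypothesis \ref{hyp} and whose harmonic measure is Lebesgue measure. These walks use infinitely many edges at each vertex, so the assumption $r<\infty$ is necessary. Moreover, the stretched exponential in Theorem \ref{main} cannot be replaced by a power of $r$.

\begin{prop}
Let $\Gamma<G$ be a torsion free cocompact lattice and let $\Omega=G/\Gamma$. There is $b>0$ such that, for all large $r$, some invariant network of length density at most $r$ carries weights which satisfy Hypothesis \ref{hyp} and have $\dim\nu_x\geq n-\exp(-r^b)$.
\end{prop}

\begin{proof}
For small $h$, lift a maximal $h$-separated subset of $\Gamma\backslash X$ to a set $V\subset X$, and join all pairs of points at distance at most one. The length density is $O(h^{-2n-2})$.

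Let $P_x(z,\xi)$ be the Poisson kernel, normalised to equal one at $z=x$. In the ball model centred at $x\in V$, fix a small Euclidean ball $B$ about the centre. On $B$, both $P_x(\cdot,\xi)$ and its logarithm are within $C2^{-D}$ of their Taylor polynomials of degree $D$, uniformly in $\xi$. By the mean value property and Jensen's inequality, their averages over $B$ are $1$ and a constant $-b_0<0$ respectively.

Let $D=\lfloor ch^{-1/(2n+4)}\rfloor$, with $c$ small. We claim that some probability vector $p(x,\cdot)$ on $V\cap B$ reproduces the average over $B$ of every polynomial of degree at most $D$. Otherwise Farkas' lemma gives such a polynomial $f$ which is non-negative on $V\cap B$ and has negative average. Normalise it so that $\sup_B|f|=1$. Markov's inequality $|\nabla f|\leq CD^2$ shows that $f\geq-ChD^2$ on $B$. So $f$ attains the value $1$, and $f\geq\frac12$ on a set of measure at least $c'D^{-2n-2}$. Its average is then positive, a contradiction.

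Choose the vectors $p(x,\cdot)$ equivariantly. Let $\pi$ be a stationary vector for the induced finite chain on $\Gamma\backslash V$, and put $w(x,y)=\pi(x)p(x,y)$. The function $-\log P_x(X_k,\xi)$ is at most $n\,d(x,X_k)$, and it has bounded increments with conditional mean at least $b_0/2$. So the speed is at least $b_0/2n$, and Hypothesis \ref{hyp} holds. Also $\E P_x(X_k,\xi)\leq e^{\gamma k}$ for every $\xi$, where $\gamma=C2^{-D}$.

Let $\zeta>0$. By Lemma \ref{ends} there are a constant $v\geq b_0/2n$ and an event of positive probability on which, for all $k\geq k_0$, the point $X_k$ is within $\zeta k$ of the point at distance $vk$ along the ray to $\eta$. On this event, $\eta\in B(\xi,e^{-vk})$ implies that $P_x(X_k,\xi)\geq ce^{n(v-\zeta)k}$. So the law of $\eta$ restricted to the event gives each ball of radius $e^{-vk}$ mass at most $Ce^{(\gamma+n\zeta-nv)k}$. By the mass distribution principle $\dim\nu_x\geq n-(\gamma+n\zeta)/v$. Letting $\zeta\to0$ completes the proof.
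\end{proof}

We do not know the optimal exponent of $r$, or whether the dependence on $\kappa$ can be removed for networks of bounded geometry. Finally, section 5 uses hyperplanes in an essential way. Our argument therefore says nothing about the singularity conjecture in other symmetric spaces.

\end{document}
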